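\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Rat}{\operatorname{Rat}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Rational dilation on curves]{Rational dilation on singular curves and spectral sets of finite matrix level}
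\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A commutative tuple of Hilbert-space operators has a normal dilation to the distinguished boundary of a compact set $X$ exactly when it satisfies the von Neumann inequality over $X$ for matrix-valued functions of every size. The rational dilation problem asks whether size one is already enough. We solve this problem for bordered algebraic curves with arbitrary singularities, and in particular for all distinguished varieties: rational dilation holds if and only if each connected component is a disk, an annulus, or a pair of disks crossing at one point. In every other case no finite size is enough. For each $k$ there is a commutative tuple of matrices which satisfies the inequality for all $k\times k$ functions and violates it for a $(k+1)\times(k+1)$ function. This appears to be new even for a planar domain with two holes. We obtain the same conclusion for the tetrablock.
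\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

The dilation theorem of Sz.-Nagy shows that the von Neumann inequality for a Hilbert-space contraction, which concerns scalar polynomials, carries with it the same inequality for matrix polynomials of every size. Arveson \cite{Arveson} identified this passage from scalars to matrices as the essential point in dilation theory. Let $X\subset\C^d$ be compact, let $\Rat(X)$ be the algebra of rational functions without poles on $X$, and let ${\mathbf T}=(T_1,\dots,T_d)$ be a commutative operator tuple with spectrum in $X$. Let us say that $X$ is a {\em $k$-spectral set} for ${\mathbf T}$ if
$$
\|F({\mathbf T})\|\le\sup_{x\in X}\|F(x)\|\quad\text{for all }F\in M_k(\Rat(X)).
$$
For $k=1$ this is the usual notion of a {\em spectral set}. Arveson proved that ${\mathbf T}$ dilates to a commutative normal tuple with spectrum in the distinguished boundary of $X$ if and only if $X$ is $k$-spectral for every $k$. One says that {\em rational dilation holds on $X$} if the single condition $k=1$ always suffices. Where it does not, one may still hope that some fixed $k$ suffices. The existence of a dilation could then be tested on functions of one fixed size.

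Rational dilation holds on the annulus \cite{Agler}, the bidisk \cite{Ando} and the symmetrized bidisk \cite{AY}. It fails on triply connected planar domains \cite{AHR,DM} and on symmetric domains of higher connectivity \cite{Pickering}. For the tetrablock, Ball and Sau \cite{BS} found a gap in the counterexample proposed in \cite{Pal}, and failure was established recently by Mandal and Ray \cite{MR}.

Another natural class consists of the distinguished varieties of Agler and McCarthy \cite{AM}, the algebraic curves which leave the bidisk through the torus. Here the problem asks for an And\^o dilation which satisfies a prescribed polynomial equation. Dritschel, Jury and McCullough \cite{DJM} showed that rational dilation holds on the curve $z^2=w^2$ and fails on the curve $z^3=w^2$. Dritschel and Undrakh \cite{DU} extended the negative result to curves associated with the algebras $\C+B\cdot A(\D)$, where $B$ is a finite Blaschke product with at least two zeros. These negative results for planar domains and curves all concern the step from $k=1$ to $k=2$. To our knowledge nothing has been known there about higher levels.

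In the present paper we answer both questions for all bordered curves, which may be singular and reducible. The answer depends on one number, the arithmetic genus $g$ of the double of the curve (Theorems \ref{T:main} and \ref{T:curves}).
\begin{enumerate}
\item If $g\le1$, the curve is a disk, an annulus, or two disks crossing at one point, and rational dilation holds.
\item If $g\ge2$, then for {\em every} $k\ge1$ there is a commutative tuple of matrices for which the curve is $k$-spectral but not $(k+1)$-spectral.
\end{enumerate}
Thus either the first matrix level decides the existence of a dilation, or no level does. For a distinguished variety of bidegree $(m,n)$ which is smooth on the torus, the first alternative occurs exactly when $(m-1)(n-1)\le1$. We also show that the tetrablock falls under the second alternative (Theorem \ref{T:tetra}).

The dilation theorems needed in (1) are known, and our work lies in (2). We borrow three ideas. The first is the description of functions with positive real part by measures subject to finitely many moment conditions; see \cite{AHR,DM} and, for matrix functions, \cite{BG}. The second is the cone separation argument of \cite{DM,DJM}. The third, from the same two papers, is that a decomposition of the kernel $I-F(z)F(z')^*$ can be constrained by multiplying it by a reproducing kernel. We add an explicit $n\times n$ matrix measure built from two orthonormal bases, and we use all the representing measures of a point at once. Every summand of the resulting kernel is then governed by a matrix which commutes with the projections onto both bases. No theta functions or lists of test functions are needed.

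We do not determine the domains in $\C^2$ on which rational dilation holds, and we do not know whether the dichotomy above is valid for all compact sets.

\section{The rational dilation problem for curve algebras: sufficient conditions and necessary conditions}

Let $R$ be a disjoint union of surfaces $R_1,\dots,R_c$, each the interior of a compact connected Riemann surface with nonempty boundary. Let $A(R)$ be the algebra of functions continuous on $\overline R$ and holomorphic on $R$. We write $Y$ for the Schottky double of $R$, $\tau$ for its reflection, and $f^\#=\overline{f\circ\tau}$, taken entrywise for vectors and matrices. For a square matrix we put $\re G=(G+G^*)/2$. We use the basic theory of Hardy spaces on $R$, for which see \cite{Heins,Royden}.

A {\em curve algebra} is a unital subalgebra $\cA$ of $A(R)$ which contains all functions in $A(R)$ vanishing on some fixed effective divisor $\Delta$ in $R$. It is closed and has finite codimension $\delta$. We call $\cA$ {\em connected} if the only locally constant functions in $\cA$ are the constants. Every curve algebra is a finite direct sum of connected ones. The {\em genus} of a connected curve algebra is
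\begin{equation}\label{genus}
g=\gamma_1+\dots+\gamma_c+2\delta-c+1,
\end{equation}
where $\gamma_i$ is the genus of the double of $R_i$, which is also the first Betti number of $R_i$.

By a {\em representation} we mean a unital homomorphism $\pi\colon\cA\to\cB(\cH)$. It is {\em $k$-contractive} if its entrywise extension $\pi_k$ to $M_k(\cA)$ is contractive for the supremum norm. The {\em cross algebra} is $\{(f_1,f_2)\in A(\D)\oplus A(\D)\colon f_1(0)=f_2(0)\}$.

\begin{thm}\label{T:main}
Let $\cA$ be a connected curve algebra of genus $g$.
\begin{enumerate}
\item If $g\le1$, then $\cA$ is, up to a conformal change of $R$, the disk algebra, an annulus algebra or the cross algebra. Every contractive representation of $\cA$ is completely contractive.
\item If $g\ge2$, then for every $k\ge1$ there is a finite-dimensional representation of $\cA$ which is $k$-contractive but not $(k+1)$-contractive. It can be chosen similar to a direct sum of evaluations at points of $R$.
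\end{enumerate}
\end{thm}

For the rest of this section $\cA$ is a connected curve algebra. Let $\cO$ be the algebra of holomorphic functions on $R$ whose jet along $\Delta$ is the jet of an element of $\cA$. Then $\cO$ is closed under locally uniform limits, it has codimension $\delta$ in the space $O(R)$ of all holomorphic functions, and $\cO\cap A(R)=\cA$. We record two further facts.
\begin{enumerate}
\item[(O1)] If $G\in M_n(\cO)$ is invertible at every point, then $G^{-1}\in M_n(\cO)$. Indeed the jets form a finite-dimensional algebra, so the inverse of an invertible jet is a polynomial in that jet.
\item[(O2)] If $R$ is split into two nonempty unions of components $R'$ and $R''$, then every $f\in\cO$ takes a common value on $\Delta\cap R'$ and $\Delta\cap R''$. Otherwise some polynomial in $f$ would have the same jet as the indicator function of $R'$, and that function would belong to $\cA$.
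\end{enumerate}

\subsection{Harmonic functions and representing measures}

\begin{lemma}\label{L:pos}
If $f\in\cO$ and $\re f\ge0$, then $\re f$ is either identically zero or strictly positive on all of $R$.
\end{lemma}

\begin{proof}
On each component $\re f$ is zero or strictly positive. By (O2) the two cases cannot both occur.
\end{proof}

Fix a smooth arc length $dx$ on $\partial R$. Let $\cP(z,x)$ be the corresponding Poisson kernel, equal to zero when $z$ and $x$ belong to different components, and let $\cP[\sigma]$ be the Poisson integral of a measure $\sigma$.

\begin{lemma}\label{L:nu}
There is a continuous map $\nu=(\nu_1,\dots,\nu_g)\colon\partial R\to\R^g$, with linearly independent components, which has the following properties.
\begin{enumerate}
\item For a real measure $\sigma$ on $\partial R$, the function $\cP[\sigma]$ is the real part of a function in $\cO$ if and only if $\int\nu\,d\sigma=0$.
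\item $\int f\nu\,dx=0$ for all $f\in\cA$.
\item If $t\in\R^g$ and $t\cdot\nu$ vanishes on an arc of $\partial R_i$, then it vanishes on all of $\partial R_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
A real harmonic function $u$ on $R$ is the real part of some $f\in O(R)$ if and only if $\sum\gamma_i$ independent periods vanish. In that case $f$ is determined modulo $i{\mathcal L}$, where ${\mathcal L}$ is the space of real locally constant functions. It can be chosen in $\cO$ if and only if its class in $O(R)/(\cO+i{\mathcal L})$ is zero. Since $\cO\cap i{\mathcal L}=i\R$, this quotient has real dimension $2\delta-c+1$.

Hence $\re\cO$ is the common kernel of $g$ independent functionals $\varphi_1,\dots,\varphi_g$ on the real harmonic functions, continuous for locally uniform convergence. Put $\nu_l(x)=\varphi_l(\cP(\cdot,x))$. Then $\varphi_l(\cP[\sigma])=\int\nu_l\,d\sigma$, which gives (1). The $\nu_l$ are independent because Poisson integrals are dense in the harmonic functions. Item (2) follows from (1) applied to $\re f\,dx$ and $\im f\,dx$.

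By (2), the restriction of $(t\cdot\nu)\,dx$ to $\partial R_i$ annihilates the functions in $A(R_i)$ which vanish on $\Delta$. By the F.~and M.~Riesz theorem it is the boundary value of a meromorphic differential on $R_i$ which is of Hardy class near the boundary. This gives (3).
\end{proof}

Put $H^2_\cA=H^2(R)\cap\cO$. This is the closure of $\cA$ in $L^2(\partial R)$.

\begin{lemma}\label{L:rep}
For each $y\in R$ there are measures $m_0,\dots,m_g$ on $\partial R$, with continuous strictly positive densities, such that
\begin{enumerate}
\item $\int f\,dm_l=f(y)$ for all $f\in\cA$ and all $l$;
\item if $b\in L^2(\partial R)$ and $\int bf\,dm_l=0$ for all $f\in H^2_\cA$ and all $l$, then $b\in H^2_\cA$ and $b(y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that $\cP(y,\cdot)+t\cdot\nu$ is strictly positive for some $t\in\R^g$. If not, the Hahn--Banach theorem separates this affine family from the open cone of strictly positive functions. We obtain a positive measure $\sigma\ne0$ with $\int\nu\,d\sigma=0$ and $\cP[\sigma](y)\le0$, contrary to Lemmas \ref{L:nu}(1) and \ref{L:pos}. With such a $t$ and a small $\varepsilon>0$, put
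$$
dm_0=(\cP(y,x)+t\cdot\nu(x))\,dx,\qquad dm_l=dm_0+\varepsilon\nu_l(x)\,dx\quad(1\le l\le g).
$$
Then (1) follows from Lemma \ref{L:nu}(2). By approximation it remains true for products of two functions in $H^2_\cA$.

Let $b$ be as in (2). Taking $f=1$ and subtracting, we get $\int b\nu\,dx=0$. By Lemma \ref{L:nu}(1) and the $L^2$ boundedness of conjugation, $b=f_1+\overline{f_2}$ with $f_1,f_2\in H^2_\cA$, and we may assume $f_2(y)=0$. Then
$$
0=\int bf_2\,dm_0=\int|f_2|^2\,dm_0 .
$$
So $b=f_1$, and $f_1(y)=\int b\,dm_0=0$.
\end{proof}

The next lemma needs some care when $R$ is disconnected, since $\nu(\partial R_i)$ may then lie in a proper subspace.

\begin{lemma}\label{L:simplex}
If $g\ge1$, there are distinct points $x_0,\dots,x_g\in\partial R$ and numbers $c_0,\dots,c_g>0$ such that $\sum c_i\nu(x_i)=0$ and any $g$ of the vectors $\nu(x_i)$ are linearly independent.
\end{lemma}

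\begin{proof}
Since $\int\nu\,dx=0$ and the $\nu_l$ are independent, $0$ is interior to the convex hull of $\nu(\partial R)$. Hence it is interior to the convex hull of $\nu(\Pi)$ for some finite set $\Pi$. Among all such sets of a given size, choose $\Pi$ with the largest number of subsets on which $\nu$ is linearly independent.

Let $\Pi_0\subset\Pi$ be minimal such that $\sum_{x\in\Pi_0}c_x\nu(x)=0$ with all $c_x>0$. By minimality this is the only linear relation on $\Pi_0$, up to a factor. So $\nu$ is independent on every proper subset of $\Pi_0$. By Lemmas \ref{L:nu}(1) and \ref{L:pos}, $\Pi_0$ meets every $\partial R_i$.

Let $U$ be the span of $\nu(\Pi_0)$, and suppose that $\nu(\partial R_i)\not\subset U$ for some $i$. Take $x\in\Pi_0\cap\partial R_i$. By Lemma \ref{L:nu}(3) there are points $x'$ arbitrarily close to $x$ with $\nu(x')\notin U$. Replacing $x$ by such a point makes $\nu$ independent on $\Pi_0$. It preserves all the independent subsets, and it keeps $0$ in the interior of the convex hull. This contradicts the choice of $\Pi$. Hence $U=\R^g$, and $\Pi_0$ has $g+1$ points.
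\end{proof}

\subsection{Sufficient conditions for rational dilation}

We quote the three known positive results in dimension one.

\begin{thm}\label{T:known} {\rm (Sz.-Nagy; Agler \cite{Agler}; Dritschel, Jury and McCullough \cite{DJM}.)}
Every contractive representation of the disk algebra, of the algebra of an annulus $\{r\le|z|\le1\}$, or of the cross algebra is completely contractive.
\end{thm}

In \cite{DJM} the cross algebra appears as the algebra of the variety $z^2=w^2$ in the bidisk.

\begin{proof}[Proof of Theorem \ref{T:main}(1)]
The locally constant functions span a space of dimension $c-1$ modulo $\cA$, so $\delta\ge c-1$ and $g\ge\sum\gamma_i+c-1$. Thus $g\le1$ forces $c\le2$.

If $c=1$, then $g=\gamma_1+2\delta$. So $\delta=0$ and $R$ is a disk or an annulus.

If $c=2$, then $R$ consists of two disks and $\delta=1$. A vector space is not a finite union of proper subspaces, so (O2) gives points $a\in R_1$ and $b\in R_2$ with $f(a)=f(b)$ for all $f\in\cA$. As $\delta=1$, this is the only constraint, and $\cA$ is the cross algebra. Theorem \ref{T:known} completes the proof.
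\end{proof}

\subsection{Necessary conditions for a matrix level to be sufficient}

Let $\Lambda\subset R$ be finite and let $n,k\ge1$. By an {\em elementary kernel of level $k$} on $\Lambda$ we mean an $M_n$-valued kernel
\begin{equation}\label{elem}
C(z,z')=h(z)\bigl(I-\Phi(z)\Phi(z')^*\bigr)h(z')^*,\qquad z,z'\in\Lambda,
\end{equation}
where $h$ is any function from $\Lambda$ to the $n\times k$ matrices and $\Phi\in M_k(\cO)$ satisfies $\|\Phi(z)\|\le1$ on $R$. The following is the usual separation argument, carried out at level $k$.

\begin{proposition}\label{P:sep}
Let $F\in M_n(\cA)$. Suppose that $I-F(z)F(z')^*$ is not a finite sum of elementary kernels of level $k$ on $\Lambda$. Then there is a $k$-contractive representation $\pi$ of $\cA$, similar to a finite direct sum of evaluations at points of $\Lambda$, with $\|\pi_n(F)\|>1$.
\end{proposition}

\begin{proof}
Fix $a\in R$, and let $\cS$ be the set of $\Phi\in M_k(\cO)$ with $\|\Phi\|\le1$ and $\Phi(a)=0$. By Montel's theorem $\cS$ is compact. Lemma \ref{L:pos}, applied to $1-\langle\Phi\xi,\eta\rangle$ for unit vectors $\xi,\eta$, shows that $\|\Phi(z)\|<1$ for all $\Phi\in\cS$ and $z\in R$.

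Let $\cC$ be the cone of finite sums of kernels \eqref{elem} with $\Phi\in\cS$, regarded as Hermitian matrices indexed by $\Lambda\times\{1,\dots,n\}$. It is generated by a compact set on which the trace is strictly positive, so it is closed. Taking $\Phi=0$, we see that it contains all positive semidefinite matrices.

Let $\Psi\in M_k(\cA)$ have norm less than $1$. Composing $\Psi$ with an automorphism of the matrix ball which sends $\Psi(a)$ to $0$, and using (O1), we obtain $\Phi\in\cS$ and a matrix function $q$ with
\begin{equation}\label{mobius}
I-\Psi(z)\Psi(z')^*=q(z)\bigl(I-\Phi(z)\Phi(z')^*\bigr)q(z')^*.
\end{equation}
Hence $\cC$ also contains all the kernels \eqref{elem} built from $\Psi$.

By hypothesis $C_F=[I-F(z)F(z')^*]$ is not in $\cC$. So there is a Hermitian matrix $J$ with $\operatorname{tr}(CJ)\ge0$ for $C\in\cC$ and $\operatorname{tr}(C_FJ)<0$. Then $J\ge0$. Since the trace is nonnegative on $\cC$, we may add a small multiple of the identity and assume that $J$ is positive definite. Let $\cH$ be a Hilbert space with a basis $\{e_{z,i}\}$ whose Gram matrix is $J$, so that
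$$
\operatorname{tr}(CJ)=\sum_{z,z',i,j}C(z,z')_{ij}\,\langle e_{z',j},e_{z,i}\rangle .
$$
Define a representation by $\pi(f)^*e_{z,i}=\overline{f(z)}\,e_{z,i}$.

Every $\xi\in\cH^k$ has components $\xi_l=\sum_{z,i}\overline{h_{il}(z)}\,e_{z,i}$ for some $h$. If $C$ is the kernel \eqref{elem} built from $h$ and $\Psi$, then
$$
\|\xi\|^2-\|\pi_k(\Psi)^*\xi\|^2=\operatorname{tr}(CJ)\ge0 .
$$
Thus $\pi$ is $k$-contractive. The same computation with $F$ in place of $\Psi$ and $h=I_n$ gives $\|\pi_n(F)\|>1$.
\end{proof}

We now assume $g\ge2$, fix $n\ge2$, and construct the function $F$. Let $x_i$ and $c_i$ be as in Lemma \ref{L:simplex}. There is a linear combination $\lambda$ of $\nu_1,\dots,\nu_g$ with
$$
\lambda(x_0)=1,\qquad\lambda(x_2)=\dots=\lambda(x_g)=0,
$$
and then $\lambda(x_1)=-c_0/c_1<0$. Let $P_1,\dots,P_n$ be the rank-one projections onto the standard basis of $\C^n$, and let $Q_1,\dots,Q_n$ be those onto the Fourier basis. A matrix commuting with all of them is both diagonal and circulant, and so is scalar.

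Choose distinct points $s_1,\dots,s_n\in\partial R$ near $x_0$ and $t_1,\dots,t_n\in\partial R$ near $x_1$. Put
$$
\Xi=\{s_1,\dots,s_n,t_1,\dots,t_n,x_2,\dots,x_g\},\qquad
M(s_j)=\frac{P_j}{\lambda(s_j)},\qquad M(t_j)=-\frac{Q_j}{\lambda(t_j)} .
$$
Then $\sum_j\lambda(s_j)M(s_j)+\sum_j\lambda(t_j)M(t_j)=I-I=0$. The vectors $\nu(x_2),\dots,\nu(x_g)$ form a basis of the kernel of the functional defining $\lambda$. So there are unique Hermitian matrices $M(x_2),\dots,M(x_g)$ such that
\begin{equation}\label{moment}
\sum_{x\in\Xi}\nu(x)\otimes M(x)=0 .
\end{equation}
As $s_j\to x_0$ and $t_j\to x_1$, we have $M(x_i)\to(c_i/c_0)I$. We fix the points so close that $M(x_2),\dots,M(x_g)$ are positive definite. The hypothesis $g\ge2$ serves only to provide the point $x_2$, at which $M$ is invertible.

Expanding $M$ in a basis of the Hermitian matrices and using \eqref{moment} with Lemma \ref{L:nu}(1), we obtain $G\in M_n(\cO)$ with
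$$
\re G=\sum_{x\in\Xi}\cP(\cdot,x)M(x).
$$
By Lemma \ref{L:pos}, $\re G$ is positive definite at every point of $R$.

For $x\in\partial R$ choose a local coordinate $\zeta_x$ on $Y$, vanishing at $x$ and real on $\partial R$, such that $\cP(\cdot,x)-\re(i/\zeta_x)$ extends harmonically across $x$. By reflection $G$ is meromorphic on $Y$ and $G^\#=-G^{\mathsf T}$. Its only poles are at the points $x\in\Xi$, where the principal part is $iM(x)/\zeta_x$. Put
$$
F=(G+I)^{-1}(G-I).
$$
Then $F$ is meromorphic on $Y$ and $\|F(z)\|<1$ on $R$. Hence $F$ is holomorphic near $\overline R$. It is unitary on $\partial R$, and it belongs to $M_n(\cA)$ by (O1).

For $y\in R$ let $m_0,\dots,m_g$ be as in Lemma \ref{L:rep}. Let $W(y,l)$ be the orthogonal complement of $F(H^2_\cA)^n$ in $(H^2_\cA)^n$ for the inner product of $L^2(m_l)$. This space is finite-dimensional, because $F(H^2_\cA)^n$ contains every vector of $H^2$ functions which vanishes on the sum of $\Delta$ and the zero divisor of $\det F$ in $R$.

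\begin{lemma}\label{L:min}
If $u\in\bigcap_{l=0}^gW(y,l)$, then $(G+I)u=(G+G(y)^*)\xi$ for some $\xi\in\C^n$.
\end{lemma}

\begin{proof}
Put $v=\overline{F^*u}$ on $\partial R$. The orthogonality relations say that each entry of $v$ satisfies the hypothesis of Lemma \ref{L:rep}(2). So $v\in(H^2_\cA)^n$ and $v(y)=0$. On $\partial R$ we have $u=Fv^\#$, and the two sides are of Hardy class on opposite sides of $\partial R$. Hence $u$ continues holomorphically across $\partial R$ and is meromorphic on $Y$.

Put $w=(G+I)u$. On $\partial R\setminus\Xi$ we have $w=(G-I)\overline v$, and therefore
\begin{equation}\label{wsharp}
w^\#=-(G^{\mathsf T}+I)v .
\end{equation}
Thus both $w$ and $w^\#$ belong to $\cO^n$. The only poles of $w$ on $Y$ are at the points $x\in\Xi$, with principal parts $ir(x)/\zeta_x$, where $r(x)=M(x)u(x)$.

The entries of $(w-w^\#)/2$ and $(w+w^\#)/2i$ lie in $\cO$ and are purely imaginary on $\partial R\setminus\Xi$. Their principal parts at $x$ are $i/\zeta_x$ times the real and the imaginary parts, respectively, of the entries of $r(x)$. So their real parts are the Poisson integrals of the corresponding point masses. Lemma \ref{L:nu}(1) now gives
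\begin{equation}\label{moment2}
\sum_{x\in\Xi}\nu(x)\otimes r(x)=0 .
\end{equation}
In particular we may define
$$
\xi=\sum_j\lambda(s_j)r(s_j)=-\sum_j\lambda(t_j)r(t_j).
$$
Since $r(s_j)\in\operatorname{Ran}P_j$ and $r(t_j)\in\operatorname{Ran}Q_j$, it follows that $r(s_j)=M(s_j)\xi$ and $r(t_j)=M(t_j)\xi$. Comparing \eqref{moment2} with \eqref{moment}, we get $r(x_i)=M(x_i)\xi$ for $i\ge2$ as well.

Hence $w-G\xi$ has no poles on $Y$, and so it is locally constant. As it lies in $\cO^n$, it is a constant vector $\eta$. Finally $w^\#=\overline\eta-G^{\mathsf T}\overline\xi$ vanishes at $y$ by \eqref{wsharp}, which gives $\eta=G(y)^*\xi$.
\end{proof}

\begin{proposition}\label{P:nodec}
There is a finite set $\Lambda\subset R$ on which $I-F(z)F(z')^*$ is not a finite sum of elementary kernels of level $k$, for any $k<n$.
\end{proposition}

\begin{proof}
We first choose $\Lambda$. For $z,y\in R$ put $S(z,y)=G(z)+G(y)^*$. This matrix has positive definite real part and so is invertible. Fix $y_2\in R$, and take $y_1\in R$ so close to $x_2$ that $D=G(y_1)^*-G(y_2)^*$ is invertible. Put
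$$
L(z)=S(z,y_2)^{-1}S(z,y_1)=I+S(z,y_2)^{-1}D .
$$
Let $\Lambda_0$ be a finite set containing $y_1$ and $y_2$ such that $L(\Lambda_0)$ and $L(R)$ have the same linear span. Let $\Lambda\supset\Lambda_0$ be a finite set such that restriction to $\Lambda$ is injective on the finite-dimensional space $\sum_{y\in\Lambda_0}\sum_lW(y,l)$.

Suppose that $I-F(z)F(z')^*$ is a finite sum of elementary kernels of level $k<n$ on $\Lambda$, and let $C$ be one of the summands. We shall show that $C(y_1,y_1)=0$. As this then holds for every summand, it contradicts $\|F(y_1)\|<1$.

Fix $y\in\Lambda_0$ and $l$, and let $\kappa$ be the reproducing kernel of $H^2_\cA$ for the measure $m_l$ attached to $y$. By Lemma \ref{L:rep}(1), $\kappa(\cdot,y)=1$. Each $\Phi$ in \eqref{elem} is a contractive multiplier of $(H^2_\cA)^k$, so the product of any elementary kernel with $\kappa$ is positive semidefinite. Hence, as matrices over $\Lambda$,
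$$
0\le\bigl[C(z,z')\kappa(z,z')\bigr]\le\bigl[(I-F(z)F(z')^*)\kappa(z,z')\bigr].
$$
The kernel on the right is the reproducing kernel of $W(y,l)$. The range of the smaller matrix is contained in that of the larger. Taking $z'=y$, we find that each column of $C(\cdot,y)$ is the restriction to $\Lambda$ of an element of $W(y,l)$. By the choice of $\Lambda$, this element does not depend on $l$. Lemma \ref{L:min} therefore gives a matrix $\Theta(y)$ with
\begin{equation}\label{theta}
(G(z)+I)\,C(z,y)\,(G(y)^*+I)=S(z,y)\Theta(y),\qquad z\in\Lambda,\ y\in\Lambda_0 .
\end{equation}

The left side of \eqref{theta} is a Hermitian kernel, so
$$
S(z,y)\Theta(y)=\Theta(z)^*S(z,y),\qquad z,y\in\Lambda_0 .
$$
Using this with $y=y_1$ and $y=y_2$ to eliminate $\Theta(z)^*$, we get
\begin{equation}\label{intertwine}
L(z)\Theta(y_1)=\Theta(y_2)L(z).
\end{equation}
This holds for $z\in\Lambda_0$, and hence for all $z\in R$. Since $M(x_2)$ is invertible, $L(z)\to I$ as $z\to x_2$. Thus $\Theta(y_1)=\Theta(y_2)$, and we call this matrix $\Theta$.

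By \eqref{intertwine}, $\Theta$ commutes with $(L(z)-I)^{-1}=D^{-1}S(z,y_2)$ for all $z\in R$. Taking principal parts, we see that it commutes with $D^{-1}M(x)$ for all $x\in\Xi$. In particular it commutes with each $D^{-1}P_j$ and each $D^{-1}Q_j$, and with the sum $\sum_jD^{-1}P_j=D^{-1}$. So it commutes with every $P_j$ and $Q_j$, and is scalar.

It now follows from \eqref{theta} that $C(y_1,y_1)$ is either zero or invertible. Its rank is at most $k<n$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(2)]
Take $n=k+1$. The function $F$ has norm one, and Propositions \ref{P:nodec} and \ref{P:sep} give a $k$-contractive representation of the required kind with $\|\pi_{k+1}(F)\|>1$.
\end{proof}

\section{Spectral sets with special structure}

\subsection{Algebraic curves and distinguished varieties}

Let $Z\subset\C^d$ be a reduced algebraic curve, and let $\iota$ be its normalization map. Let $p$ be a polynomial such that
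$$
X=\{x\in Z\colon|p(x)|\le1\}
$$
is compact, and such that $p\circ\iota$ has no critical point over the unit circle. We call $X$ a {\em bordered algebraic curve}, and we put $V=\{x\in Z\colon|p(x)|<1\}$. The singularities of $Z$ are arbitrary and may lie on the boundary $X\setminus V$.

\begin{thm}\label{T:curves}
Rational dilation holds on a bordered algebraic curve $X$ if and only if each connected component of $V$ is biholomorphic to the disk, to an annulus, or to $\{(z,w)\in\D^2\colon zw=0\}$. In all other cases, for every $k\ge1$ there is a commutative tuple of diagonalizable matrices with joint eigenvalues in $V$ for which $X$ is $k$-spectral but not $(k+1)$-spectral.
\end{thm}

\begin{proof}
The set $X$ is polynomially convex, so $\Rat(X)$ and the polynomials have the same closure ${\mathrm P}(X)$ in $C(X)$. Put $R=\iota^{-1}(V)$, and let $\cA$ consist of the $f\in A(R)$ which come from holomorphic functions on $V$. A germ on the normalization descends to $Z$ if it vanishes to a sufficiently high order $N$ at the points over a singularity. Thus $\cA$ is a curve algebra. Its connected summands correspond to the components of $V$, and by Theorem \ref{T:main}(1) those of genus at most one correspond to the three types listed. We regard ${\mathrm P}(X)$ as a subalgebra of $\cA$.

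It remains to deal with singularities on the boundary. Let $\Sigma\subset\T$ be the finite set of values of $p$ at these points, and put
$$
e_j(\zeta)=\prod_{\omega\in\Sigma}\Bigl(\frac{1-\overline\omega\zeta}{1+j^{-1}-\overline\omega\zeta}\Bigr)^{N}.
$$
Then $|e_j|\le1$ on $\overline\D$, and $e_j\to1$ on $\overline\D\setminus\Sigma$. We claim that
\begin{equation}\label{ej}
f\cdot e_j(p)\in{\mathrm P}(X)\quad\text{for all }f\in\cA .
\end{equation}
By approximation we may assume that $f$ is holomorphic near $\overline R$. Then $fe_j(p)$ descends to a holomorphic function near $X$ in $Z$, and the Oka--Weil theorem gives \eqref{ej}.

Suppose that some summand of $\cA$ has genus at least two. Theorem \ref{T:main}(2) gives a $k$-contractive representation $\pi$ of $\cA$, similar to a sum of point evaluations, and $F\in M_{k+1}(\cA)$ of norm one with $\|\pi_{k+1}(F)\|>1$. Since $\pi_{k+1}(Fe_j(p))\to\pi_{k+1}(F)$, it follows from \eqref{ej} that the restriction of $\pi$ to ${\mathrm P}(X)$ is not $(k+1)$-contractive. The images of the coordinate functions form the required tuple.

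Now suppose that all the summands have genus at most one. Let $\pi$ be a contractive representation of ${\mathrm P}(X)$ on $\cH$, and put $T=\pi(p)$. By the mean ergodic theorem, the orthogonal projection $E_\omega$ onto $\operatorname{Ker}(T-\omega)$ is a strong limit of polynomials in $T$. So it reduces $\pi$. Also $e_j(T)\to I-\sum_{\omega\in\Sigma}E_\omega$ strongly.

On $E_\omega\cH$ we have
$$
\|\pi(f)\|\le\inf_j\Bigl\|f\cdot\Bigl(\frac{1+\overline\omega p}2\Bigr)^j\Bigr\|_X=\max_{X\cap\{p=\omega\}}|f| .
$$
There $\pi$ factors through a contractive representation of the algebra of all functions on a finite set, and so it is completely contractive. We may therefore assume that $e_j(T)\to I$ strongly.

For $f\in\cA$ the operators $\pi(fe_j(p))$ have norm at most $\|f\|$, and
$$
\pi(fe_j(p))\,e_i(T)=\pi(fe_i(p))\,e_j(T).
$$
Hence they converge on a dense set of vectors, and so strongly, to an operator $\widetilde\pi(f)$. From $\pi(fe_j(p))\pi(f'e_j(p))=\pi(ff'e_j(p))e_j(T)$ we see that $\widetilde\pi$ is a contractive representation of $\cA$ which extends $\pi$. It sends idempotents to orthogonal projections, so it is an orthogonal sum of representations of the connected summands. By Theorem \ref{T:main}(1) it is completely contractive, and Arveson's theorem supplies the dilation.
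\end{proof}

Every distinguished variety in the bidisk is of the form $V=Z\cap\D^2$, where $Z\subset{\mathbb P}^1\times{\mathbb P}^1$ is a reduced curve contained in $\D^2\cup\T^2\cup({\mathbb P}^1\setminus\overline\D)^2$; see \cite{AM,Knese}.

\begin{corollary}\label{C:dist}
Theorem \ref{T:curves} applies to the closure of every distinguished variety. If $Z$ has bidegree $(m,n)$ and has no singular point on $\T^2$, then rational dilation holds on $\overline V$ if and only if $(m-1)(n-1)\le1$.
\end{corollary}

\begin{proof}
Take $p(z,w)=z$. Each irreducible component of $Z$ contains infinitely many points of $\T^2$, and so is invariant under $(z,w)\mapsto(1/\overline z,1/\overline w)$. This map lifts to an antiholomorphic involution of the normalization, whose fixed set is $\{|z|=1\}$. Such a fixed set is a smooth curve, so $z$ has no critical point on it. This proves the first assertion, and it shows that the normalization of $Z$ is the double of $R$.

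Suppose that $Z$ is smooth along $\T^2$. Its singular points then come in reflected pairs, with one point of each pair in $V$. Any two components of $Z$ meet, so $V$ is connected. The delta invariants of all the singular points of $Z$ add up to $2\delta$. Hence \eqref{genus} is the arithmetic genus of $Z$, which is $(m-1)(n-1)$.
\end{proof}

\begin{example}\label{E:examples}
Rational dilation holds on the variety $z^m=w^n$ in the bidisk exactly when $\min(m,n)=1$ or $m=n=2$. On all the other varieties of this family no matrix level suffices.

A curve algebra properly contained in the disk algebra has genus $2\delta\ge2$. So Theorem \ref{T:main}(2) applies to every such algebra, including those of \cite{DJM,DU}.

Let $X$ be the closure of a planar domain bounded by $h+1$ disjoint Jordan curves. The closure of $\Rat(X)$ is a curve algebra of genus $h$. If $h\ge2$, then for every $k$ there is a single matrix for which $X$ is $k$-spectral but not $(k+1)$-spectral.
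\end{example}

\subsection{Tetrablock contractions}

The tetrablock is the domain
$$
\E=\{(a_{11},a_{22},\det A)\colon A=[a_{ij}]\in M_2,\ \|A\|<1\},
$$
and a tetrablock contraction is a commutative triple having $\overline\E$ as a spectral set. The idea of coupling two noncommuting structures works here as well. We need the following description of the matrix-valued derivatives at the origin.

\begin{thm}\label{T:MR} {\rm (See \cite[Section 2]{MR}.)}
Let $F$ range over the functions in $M_k(\Rat(\overline\E))$ with $\|F\|\le1$ and $F(0)=0$. The closure of the set of triples $(\partial_1F(0),\partial_2F(0),\partial_3F(0))$ is
$$
\cD_k=\bigl\{(B_1,B_2,B_3)\in M_k^3\colon\|B_1+\omega B_2\|\le1\text{ for all }\omega\in\T,\ \|B_3\|\le1\bigr\}.
$$
\end{thm}

\begin{thm}\label{T:tetra}
For every $k\ge1$ there is a commutative triple of matrices of size $2k+2$ for which $\overline\E$ is $k$-spectral but not $(k+1)$-spectral.
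\end{thm}

\begin{proof}
Put $n=k+1$. Let $P$ be the projection onto the first basis vector of $\C^n$, and let $U$ be the cyclic shift. Only scalars commute with both. Put $(A_1,A_2,A_3)=(P,I-P,U)$ and
$$
\mu_j=\max_{B\in\cD_j}\|B_1\otimes A_1+B_2\otimes A_2+B_3\otimes A_3\| .
$$
We identify $\C^j\otimes\C^n$ with the $j\times n$ matrices in the Hilbert--Schmidt norm. The operator above then sends $H$ to $K_1+K_2$, where
$$
K_1=B_1HP+B_2H(I-P),\qquad K_2=B_3HU^{\mathsf T}.
$$
Averaging over $\omega$ gives $B_1^*B_1+B_2^*B_2\le I$. So $K_1$ and $K_2$ have norm at most $\|H\|_2$, and $\mu_j\le2$. The choice $B=A$ and $H=I$ shows that $\mu_n=2$.

Suppose that $\mu_k=2$. Then for some $B\in\cD_k$ and some $H\ne0$ we have $K_1=K_2=:K$ and $\|K\|_2=\|H\|_2$. This forces $B_2HP=0$ and $B_1H(I-P)=0$. Hence
$$
(B_1+B_2)H=K,\qquad(B_1-B_2)H=K(2P-I),\qquad B_3H=KU .
$$
A contraction which preserves the Hilbert--Schmidt norm of $H$ is isometric on the range of $H$. Therefore
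$$
H^*H=K^*K=(2P-I)K^*K(2P-I)=U^*K^*KU .
$$
So $H^*H$ commutes with $P$ and $U$, and it is a nonzero scalar. This is impossible, because $H$ has rank at most $k<n$. Thus $0<\mu_k<2$.

Now put
$$
T_i=\frac1{\mu_k}\begin{bmatrix}0&A_i\\0&0\end{bmatrix},\qquad i=1,2,3 .
$$
All products $T_iT_j$ vanish. So if $F(0)=0$, then
$$
\|F({\mathbf T})\|=\mu_k^{-1}\Bigl\|\sum_i\partial_iF(0)\otimes A_i\Bigr\| .
$$
As in \cite{Paulsen}, the identity \eqref{mobius} reduces the von Neumann inequality at each level to functions with $F(0)=0$. By Theorem \ref{T:MR}, $\overline\E$ is $j$-spectral for ${\mathbf T}$ if and only if $\mu_j\le\mu_k$. This holds for $j=k$ and fails for $j=k+1$.
\end{proof}

\begin{remark}\label{R:earlier}
For $k=1$, Theorem \ref{T:tetra} recovers the failure of rational dilation proved in \cite{MR}, with an explicit triple of $4\times4$ matrices. Its proof rests on the main computation of that paper. In all these examples $\mu_k\ge\|P+U\|>1$, so $T_3$ is a strict contraction. The two necessary conditions of \cite{BS} which are imposed on the kernel of the defect operator of $T_3$ are therefore satisfied trivially, although no tetrablock-isometric lift exists.

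On curves, the case $k=1$ of Theorem \ref{T:main}(2) contains the failures of rational dilation found in \cite{AHR,DM,Pickering,DJM,DU}. The cases $k\ge2$ bear on the realization formulas of \cite{BG}, which describe the $n\times n$ Schur class of a finitely connected domain by means of $n\times n$ test functions. Proposition \ref{P:nodec} shows that, as soon as the domain has two holes, test functions of smaller size cannot do this, for any $n\ge2$.
\end{remark}

\end{document}
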